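\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
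\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sX}{\mathsf X}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sR}{\mathsf R}
\newcommand{\eps}{\varepsilon}

\title[Stagnation points of compressible gravity waves]{The Stokes conjecture and the structure of all stagnation points of compressible gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35B65, 76B15}

\begin{document}

\begin{abstract}
Stokes predicted in 1880 that a steady gravity wave has a corner of $120^\circ$ at a stagnant crest. For compressible irrotational waves, Du and Yang [arXiv:2410.04178] identified the Stokes profile as the blow-up limit of weak solutions, assuming a growth bound for the velocity and local finiteness of the components of the air. For variational solutions they showed that the stagnation set is countable.

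We remove both assumptions and determine the free boundary itself near every stagnation point of every subsonic variational solution in the plane. The stagnation set is always locally finite. Each of its points is either a $120^\circ$ corner between two $C^1$ arcs, or a flat point at which $N+1\ge3$ arcs of class $C^1$ meet at angles $\pi/N$. Weak solutions have no flat points, so they satisfy the Stokes conjecture without further hypotheses. For analytic pressure laws, variational solutions with flat points exist for every $N$.

The proof rests on a domain variation identity relative to a smooth flow. It gives two transport laws for defect measures, which exclude air bubbles along the nodal lines and Stokes corners along the surface near a flat point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and setting}

The Stokes conjecture \cite{St} says that a steady gravity wave of extreme form has a symmetric corner of $120^\circ$ at its crest. For incompressible waves it was proved in \cite{AFT,Pl} under symmetry and monotonicity assumptions, and by V\u arv\u aruc\u a and Weiss \cite{VW} without them. Du and Yang \cite{DY} carried the method of \cite{VW} over to compressible fluids. Their theorems assume a growth bound for the velocity. They exclude degenerate, horizontally flat stagnation points only under a topological assumption, and otherwise leave open whether such points exist and whether Stokes corners can accumulate at them. This leads to the following problem, which we solve here.

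\begin{question*}
\textit{What does the free boundary of a compressible gravity wave look like near a stagnation point, if nothing is assumed about growth or topology?}
\end{question*}

\subsection{A quasilinear free boundary problem}
We use the model of \cite[Section 1]{DY}. The pressure law $p(\rho)$ satisfies $p'>0$ and is $C^2$ near the surface density $\bar\rho_0>0$. Let $g$ be the gravitational constant and $x_2^{\st}$ the stagnation height. The stream function $\psi$ of a steady irrotational flow determines the density $\rho=\rho(|\nabla\psi|^2;x_2)$ as the subsonic root of Bernoulli's law
\[
\frac{|\nabla\psi|^2}{2\rho^2}+\int_{\bar\rho_0}^{\rho}\frac{p'(s)}s\,ds=g(x_2^{\st}-x_2).
\]
Put $z=(x,y)=(x_1,x_2^{\st}-x_2)$, so that $y$ is the \emph{depth} below the stagnation level, and set
\[
u=\frac{\psi}{\bar\rho_0\sqrt{2g}},\qquad a(t,y)=\frac{\bar\rho_0}{\rho(2g\bar\rho_0^2t;\,x_2^{\st}-y)}.
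\]
Then $a$ is $C^2$ near $(0,0)$, $a(0,0)=1$, and the problem in a domain $\Omega\subset\R^2$ reads
\begin{equation}\label{eq.fbp}
\dv\bigl(a(|\nabla u|^2,y)\nabla u\bigr)=0\ \text{ in }\{u>0\},\qquad |\nabla u|^2=y\ \text{ on }\partial\{u>0\}.
\end{equation}
We call $\{u>0\}$ the fluid and $\{u=0\}$ the air, and write $\chi=\chi_{\{u>0\}}$ and $\Pi=\{y=0\}$. The stagnation set is $S=\Omega\cap\Pi\cap\partial\{u>0\}$.

\subsection{Subsonic variational and weak solutions}
Define
\[
f(P,y)=\int_0^{|P|^2}a(\tau,y)\,d\tau,\qquad \Lambda(t,y)=2ta(t,y)-\int_0^ta(\tau,y)\,d\tau,\qquad\lambda(y)=\Lambda(y,y).
\]
Thus $f_P=2aP$, $\lambda(0)=0$ and $\lambda'(0)=1$. We often omit the argument $y$.

\begin{definition}[{\cite[Section 4.1]{DY}}]\label{def.sol}
A function $u\in W^{1,2}_{\loc}(\Omega)\cap C^0(\Omega)$ is a \emph{subsonic variational solution} if the following hold.
\begin{enumerate}[(i)]
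\item $u\ge0$, $u=0$ for $y\le0$, and $u$ is a $C^2$ solution of the first equation of \eqref{eq.fbp} in the fluid.
\item Locally, $(|\nabla u|^2,y)$ stays in a compact subset of a fixed small subsonic rectangle around $(0,0)$, and $\nabla u\to0$ from the fluid side at every point of $S$.
\item For all $\xi\in C^1_c(\Omega;\R^2)$,
\begin{equation}\label{eq.stat}
\int f(\nabla u)\dv\xi+f_y(\nabla u)\xi_2-2a\nabla u\cdot D\xi\nabla u+\chi\dv(\lambda\xi)=0.
\end{equation}
\end{enumerate}
It is a \emph{subsonic weak solution} if, outside a relatively closed $\cH^1$-null set, the free boundary in $\{y>0\}$ is locally a $C^{2,\alpha}$ curve with the fluid on exactly one side, and $u$ is $C^1$ up to this curve.
\end{definition}

\section{Main results and overview of the approach}

\subsection{Main results}
We identify $z$ with $x+iy$. The Stokes profile is
\[
u_{\st}(z)=\tfrac{\sqrt2}3|z|^{3/2}\cos\bigl(\tfrac32(\arg z-\tfrac\pi2)\bigr)\quad\text{for }\tfrac\pi6<\arg z<\tfrac{5\pi}6,\qquad u_{\st}=0\ \text{ otherwise}.
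\]

\begin{definition}\label{def.types}
Translate a stagnation point to the origin.
\begin{enumerate}[(a)]
\item It is a \emph{Stokes corner} if $r^{-3/2}u(rz)\to u_{\st}$ locally uniformly and in $W^{1,2}_{\loc}(\R^2)$, and near the origin
\[
\{u>0\}=\{y>\gamma(x)\},
\]
where $\gamma(0)=0$, $\gamma$ is $C^1$ up to $0$ from each side, and $\gamma'(0^\pm)=\pm1/\sqrt3$.
\item It is a \emph{flat point of order $N\ge2$} if $u(rz)/A(r)\to\frac1N|\operatorname{Im}z^N|\chi_{\{y>0\}}$ in $W^{1,2}_{\loc}(\R^2)$ for some $A(r)=r^{N+o(1)}$, and near the origin
\[
\{u>0\}=\{y>\gamma(x)\}\setminus(\Gamma_1\cup\dots\cup\Gamma_{N-1}).
\]
Here $\gamma$ is $C^1$ with $\gamma(x)=|x|^{2N-2+o(1)}$, and $\Gamma_j$ is a $C^1$ arc leaving $0$ in the direction $e^{ij\pi/N}$. Near each point of $\Gamma_j\setminus\{0\}$, $u$ is the modulus of a $C^2$ solution of the interior equation with nonzero gradient.
\end{enumerate}
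\end{definition}

\begin{maintheorem}\label{thm.A}
Let $u$ be a subsonic weak solution. Then $S$ is locally finite in $\Omega$, and every point of $S$ is a Stokes corner.
\end{maintheorem}

\begin{remark}
Theorem A of \cite{DY} gives local finiteness and the convergence to $u_{\st}$ under two further hypotheses: the growth bound \eqref{eq.growth} below, and local finiteness of the components of the air. The $C^1$ regularity of the two branches is left there for future work.
\end{remark}

Theorem \ref{thm.A} follows from our principal result, in which no regularity of the free boundary is assumed.

\begin{maintheorem}\label{thm.B}
Let $u$ be a subsonic variational solution. Then
\begin{equation}\label{eq.growth}
|\nabla u|^2\le C_0\,y^+\quad\text{locally in }\Omega,
\end{equation}
the set $S$ is locally finite in $\Omega$, and every point of $S$ is either a Stokes corner or a flat point of some integer order $N\ge2$.
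\end{maintheorem}

\begin{remark}
Under the assumption \eqref{eq.growth}, Theorem B of \cite{DY} gives the two blow-up limits and shows that $S$ is countable. Theorem \ref{thm.B} shows that Stokes corners cannot accumulate, not even at a flat point. It also shows that the Stokes conjecture can fail only through arcs with fluid on both sides. In particular it contains Theorem C of \cite{DY}, with $C^1$ branches in place of secant tangents.
\end{remark}

The second alternative cannot be dropped.

\begin{maintheorem}\label{thm.C}
Let $p$ be real analytic near $\bar\rho_0$. For every $N\ge2$ there is a subsonic variational solution in a disc with a flat point of order $N$.
\end{maintheorem}

Table \ref{tab} compares these results with the closest earlier ones. To our knowledge, local finiteness of $S$ for all variational solutions has not been published even for incompressible waves.

\begin{table}[ht]
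\centering\small
\caption{Comparison with earlier results}\label{tab}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.21\textwidth}>{\raggedright\arraybackslash}p{.22\textwidth}>{\raggedright\arraybackslash}p{.27\textwidth}>{\raggedright\arraybackslash}p{.2\textwidth}@{}}
\toprule
&Compressible \cite{DY}&Incompressible \cite{DYZ}&This paper\\
\midrule
Growth bound&assumed&proved&proved\\
Stokes profile for weak solutions&finitely many air components&finitely many air components&always\\
$C^1$ branches&open&if also no singular points in $\{y>0\}$&always\\
$S$ locally finite&topological hypothesis&topological hypothesis&always\\
Flat points&blow-up limit&blow-up limit&full structure, examples\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Ideas of the proof}
The growth bound comes from an equation for the Hopf differential. Here we follow De Philippis, Hirsch and Nahon \cite{DHN} and Du, Yang and Zhang \cite{DYZ}, with compressibility as a perturbation. The $C^1$ branches come from an excess decay argument in the tradition of \cite{Al}, which needs neither minimality nor a sharp gradient bound.

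The main work concerns flat points. At distance $r$ from such a point the flow has speed $U\approx r^{N-1}$, far below $\sqrt r$. Two kinds of small structures are invisible in the blow-up limit.

The first is a chain of air bubbles along a nodal ray. Such chains exist for the Bernoulli problem \cite{BSS,KW}. We show that the energy concentrated around the bubbles has asymptotically constant density with respect to the velocity potential, much as in Lin's analysis of defect measures \cite{Li}. That density tends to zero at the stagnation point, which forces the chain to be absent.

The second is a train of surface waves of length $U^2\ll r$, possibly with bubbles and sharp crests. Conservation of wave action \cite{BG} suggests that such waves would steepen without bound as $U\to0$. To obtain a proof, we derive for the defect measures analogues of the integral identities of Starr \cite{Sr} and Longuet-Higgins \cite{LH}. They show that the defect of the horizontal momentum flux is positive. They also produce a place where the surface is nearly flat, and there this defect is nonpositive. The resulting energy bound is smaller than the energy of a single Stokes crest.

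\subsection{History and background}
The variational theory of Bernoulli problems began with \cite{AC} and, for quasilinear equations, \cite{ACF}. Non-minimizing variational solutions were studied by Kriventsov and Weiss \cite{KW}, who note that the modulus of a harmonic function is such a solution. Theorem \ref{thm.C} uses the same device. Stagnation sets of classical waves were studied in \cite{ST}. Cusps were excluded in \cite{VW,Mc,DY,DPY}, and flat points of rotational waves are treated in \cite{VW2,DY2}. For incompressible variational solutions, \eqref{eq.growth} was proved in \cite{DYZ}. For the existence of compressible steady waves see \cite{RW}.

\section{Notation and preliminaries}

Throughout, $u$ is a subsonic variational solution, $0\in S$, and we work near $0$. Sequence indices are usually omitted, and we pass to subsequences freely. We write $\partial=\frac12(\partial_x-i\partial_y)$. The Cauchy transform $\fC$ inverts $\bar\partial$. The Beurling transform $\fB=\partial\fC$ is bounded on $L^s$ for $1<s<\infty$ and is of weak type $(1,1)$. Standard elliptic estimates are taken from \cite{GT}.

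By \cite[Section 4]{DY}, $\mu=\dv(a\nabla u)$ is a nonnegative Radon measure, and
\begin{equation}\label{eq.mult}
\int a\nabla u\cdot\nabla(\omega u)=0\quad\text{for compactly supported Lipschitz }\omega.
\end{equation}
The only other results we take from \cite{DY} are the following.

\begin{proposition}[{\cite[Lemma 4.14, Section 7.1, Theorem B]{DY}}]\label{prop.DY}
Assume \eqref{eq.growth}.
\begin{enumerate}[(i)]
\item $\sqrt y\,|D\chi|\le C\mu$ in $\{y>0\}$.
\item Bounded sets $E$ of locally finite perimeter in $\{y>0\}$ satisfy $\int_{\{y>0\}}\sqrt y\,|D\chi_E|\ge c(\int_E\sqrt y)^{3/5}$.
\item One of two alternatives holds as $r\to0$. In the first, $r^{-3/2}u(rz)\to u_{\st}$ locally uniformly and in $W^{1,2}_{\loc}$, and $\chi(rz)\to\chi_{\{u_{\st}>0\}}$ in $L^1_{\loc}$. In the second, for an integer $N\ge2$ and a constant $c_N>0$,
\begin{equation}\label{eq.flat}
\frac{u(rz)}{A(r)}\to|W|\chi_{\{y>0\}}\ \text{ in }W^{1,2}_{\loc}(\R^2),\qquad W=\frac{\operatorname{Im}z^N}N,\quad A(r)^2=\frac{c_N}r\int_{\partial B_r}u^2.
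\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Windows}
The \emph{window} $(z_0,\rho,U)$ is the rescaling $v(z)=u(z_0+\rho z)/(\rho U)$. In a window we keep the letters $f$ and $\lambda$ for $U^{-2}f(UP,y_0+\rho y)$ and $U^{-2}\lambda(y_0+\rho y)$, and likewise for $a,\chi,\mu$ and the other derived objects. Then \eqref{eq.stat} and \eqref{eq.mult} hold for $v$. Put $\eps=y_0+\rho+U^2$. For bounded $z$ and $U^2|P|^2\le C\eps$ we have
\begin{equation}\label{eq.small}
|a-1|+|f_{PP}-2I|+|f_{PPP}|+|f_{PPy}|\le C\eps .
\end{equation}
Once \eqref{eq.growth} is known, this range of $P$ includes $\nabla v$.

\subsection{A relative domain variation identity}
For a compactly supported Lipschitz vector field $\xi$ and function $\omega$, set
\[
\cS(P,t)=f(P)\dv\xi+f_y(P)\xi_2-f_P(P)\cdot(D\xi^TP-\omega P-t\nabla\omega).
\]
This expression is even in $(P,t)$. By \eqref{eq.stat} and \eqref{eq.mult},
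\begin{equation}\label{eq.S}
\int\cS(\nabla v,v)+\chi\dv(\lambda\xi)=0.
\end{equation}
Let $w\in C^2$ solve $\dv J=0$, where $J=f_P(\nabla w)$. It need only be defined on the part of $\supp(\xi,\omega)$ of nonnegative depth. Put
\begin{align*}
\tilde f(Z,z)&=f(\nabla w+Z)-f(\nabla w)-J\cdot Z,\qquad G=\lambda-J\cdot\nabla w+f(\nabla w),\\
J^*&=J\dv\xi+(\xi\cdot\nabla)J-(J\cdot\nabla)\xi+\omega J,\\
\cQ(Z,s)&=\tilde f\dv\xi+\xi\cdot\tilde f_z-\tilde f_Z\cdot(D\xi^TZ-\omega Z-s\nabla\omega).
\end{align*}

\begin{lemma}\label{lem.rel}
Assume $\xi\cdot\nabla w=\omega w$. Then $\dv J^*=J\cdot\nabla\omega$, and pointwise
\begin{equation}\label{eq.point}
\cS(\nabla w+Z,w+s)=\dv(f(\nabla w)\xi)+J^*\cdot Z+sJ\cdot\nabla\omega+\cQ(Z,s).
\end{equation}
Moreover, with $Y=v-w$,
\begin{equation}\label{eq.rel}
\int\chi\bigl(\cQ(\nabla Y,Y)+\dv(G\xi)\bigr)=0.
\end{equation}
\end{lemma}

\begin{proof}
The field $J^*-\omega J$ is the divergence of the skew matrix $J\otimes\xi-\xi\otimes J$, so it is divergence free. Differentiating the hypothesis gives $D\xi^T\nabla w-\omega\nabla w-w\nabla\omega=-D^2w\,\xi$. Hence the left side of \eqref{eq.point} is the expression defining $\cQ$, with $\tilde f$ replaced by $f(\nabla w+Z)=f(\nabla w)+J\cdot Z+\tilde f$. This is \eqref{eq.point}.

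The same relation gives $\cQ(-\nabla w,-w)=\dv((\lambda-G)\xi)$. Subtract \eqref{eq.point} at $(-\nabla w,-w)$ from \eqref{eq.point} at $(\nabla Y,Y)$ to get
\[
\cS(\nabla v,v)=\dv(vJ^*)+\cQ(\nabla Y,Y)-\dv((\lambda-G)\xi).
\]
Multiplying by $\chi$ and using \eqref{eq.S} gives \eqref{eq.rel}.
\end{proof}

If $w$ is bounded in $C^2$, then \eqref{eq.small} gives
\begin{equation}\label{eq.Q}
\begin{split}
\cQ(Z,s)={}&|Z|^2(\dv\xi+2\omega)-2Z\cdot D\xi Z+2sZ\cdot\nabla\omega\\
&+O(\eps)\bigl((|\xi|+|D\xi|+|\omega|)|Z|^2+|\nabla\omega||s||Z|\bigr).
\end{split}
\end{equation}

We also need a quantitative form of the cancellation found by Delort \cite{De} and Evans and M\"uller \cite{EM}. It is proved in Appendix \ref{app.A}.

\begin{lemma}\label{lem.cancel}
Let $Y\in W^{1,2}(B_1)$ and $\Delta Y=\mu+\dv F$ with $\mu\ge0$. For $\varphi\in C^2_c(B_{1/2})$,
\[
\Bigl|\int\varphi\,(\partial Y)^2\Bigr|\le C\|\varphi\|_{C^2}\bigl(\|\nabla Y\|_1^2+\|F\|_2\|\nabla Y\|_2+\|F\|_2^2\bigr).
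\]
\end{lemma}

\section{The growth bound}\label{sec.growth}

Let $h=a(u_x-iu_y)^2$. Since $t\mapsto ta(t,y)$ is invertible near $0$, we may regard $n=f-a|\nabla u|^2$ and $b=\frac i2f_y$ as functions $n(|h|,y)$ and $b(|h|,y)$. They vanish at $h=0$ and satisfy
\begin{equation}\label{eq.nb}
|\partial_1n|\le C|h|,\qquad|\partial_2n|\le C|h|^2,\qquad|\partial_1b|\le C,\qquad|\partial_2b|\le C|h|.
\end{equation}
Identity \eqref{eq.stat} says that $\dv(fI-2a\nabla u\otimes\nabla u)+\lambda\nabla\chi=f_ye_2$. In complex form this is
\begin{equation}\label{eq.hopf}
\bar\partial h=\partial\bigl(n-\lambda(1-\chi)\bigr)+b+(1-\chi)\partial\lambda .
\end{equation}

\begin{proposition}\label{prop.growth}
The bound \eqref{eq.growth} holds.
\end{proposition}

\begin{proof}
Near a point of $\Pi\setminus S$ we have $u=0$, so it suffices to work near $0\in S$. Given $\eta>0$, Definition \ref{def.sol}(ii) gives $|h|\le\eta$ near $0$. Let $\|\cdot\|_\rho$ be the $L^2$ mean over a disc of radius $\rho$ with a fixed center. If $\bar\partial F=\partial S_1+S_0$ in this disc, then $F-\fB S_1-\fC S_0$ is holomorphic there. Thus $F$ is within $C(\|S_1\|_\rho+\rho\|S_0\|_\rho)$ of a holomorphic function.

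\emph{Step I: centers on $\Pi$.} By \eqref{eq.hopf}, $h$ is within $C(\eta\|h\|_\rho+\rho)$ of a holomorphic function. Let $\ell$ be the first order Taylor polynomial of that function. Since $h=0$ on a half disc, $\|\ell\|_{\theta\rho}\le C\|h-\ell\|_{\theta\rho}$. Hence, for $\theta<1/2$,
\[
\|h\|_{\theta\rho}\le C\theta^2\|h\|_\rho+C\theta^{-1}(\eta\|h\|_\rho+\rho).
\]
Choose $\theta$ and then $\eta$ so that $\|h\|_{\theta\rho}\le\frac\theta2\|h\|_\rho+C\rho$. Iteration gives $\|h\|_\rho\le C\rho$.

\emph{Step II: centers of depth $d>0$.} Step I gives $\|h\|_d\le Cd$. Let $\rho_j=\theta^jd$, let $c_j$ be the mean of $h$ over the disc of radius $\rho_j$, and let $o_j=\|h-c_j\|_{\rho_j}$. As $h=0$ a.e.\ in the air, $\|1-\chi\|_{\rho_j}\le\min(1,o_j/|c_j|)$. Subtract the constant $n(|c_j|,d)$ from $n$ in \eqref{eq.hopf} and approximate $h-c_j$ by a holomorphic function. For suitable $\theta$ and $\eta$ we get
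\[
o_{j+1}\le\tfrac14o_j+C\rho_j+C_1d\min(1,o_j/|c_j|),\qquad|c_{j+1}-c_j|\le Co_j.
\]
So $o_j\le Cd$ for all $j$, and $o_{j+1}\le\frac12o_j+C\rho_j$ whenever $|c_j|\ge4C_1d$. The sum of the $o_j$ over any run of consecutive indices with $|c_j|\ge4C_1d$ is therefore at most $Cd$. It follows that $|c_j|\le Cd$ for all $j$. Lebesgue's differentiation theorem completes the proof.
\end{proof}

\section{Non-degenerate stagnation points}\label{sec.nondeg}

We first apply the isoperimetric argument of \cite[Section 7.1]{DY} at arbitrary centers.

\begin{lemma}\label{lem.density}
If $z_0$ is near $0$ and in the closure of the fluid, then for small $t$
\[
M(t):=\int_{B_t(z_0)}\sqrt y\,\chi\ge c\bigl(t^{5/2}+\sqrt{y_0}\,t^2\bigr).
\]
\end{lemma}

\begin{proof}
We have $M>0$, and \eqref{eq.growth} gives $\mu(B_t(z_0))\le\int_{\partial B_t(z_0)}a|\nabla u|\le CM'(t)$ for a.e.\ $t$. By Proposition \ref{prop.DY}(i), the $\sqrt y$-weighted perimeter of $B_t(z_0)\cap\{u>0\}$ is at most $CM'(t)$. It is at least $cM^{3/5}$ by part (ii). For $t\le y_0/2$ it is also at least $cy_0^{1/4}M^{1/2}$, by the usual isoperimetric inequality. Integrate these two differential inequalities.
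\end{proof}

For a free boundary point $z_0$ near $0$ and $0<\rho\le y_0/2$, use the window $(z_0,\rho,\sqrt{y_0})$ to define
\[
\cE(z_0,\rho)=\min_{|e|=1}\int_{B_1}\chi|\nabla v-e|^2+(\rho/y_0)^{1/2}.
\]

\begin{lemma}\label{lem.excess}
There is $\theta\in(0,\frac12)$ with the following property. Given $\eta>0$, if $y_0+\cE(z_0,\rho)$ is small enough, then $\cE(z_0,\theta\rho)\le\frac12\cE(z_0,\rho)$. Moreover, for a minimizing $e$, in $B_{1/2}$ we have $|v-(e\cdot z)^+|<\eta$, and $v=0$ where $e\cdot z<-\eta$.
\end{lemma}

\begin{proof}
Take a sequence with $y_0+\cE\to0$. The functions $v$ are uniformly Lipschitz. Freeze $f$ and $\lambda$ at the center. This changes \eqref{eq.S} by $O(\rho/y_0)=O(\cE^2)$. Now rotate so that $e=e_2$. Since $\lambda(y_0)=\Lambda(y_0,y_0)$, we have $G=0$ for every affine $w$ with $|\nabla w|=1$.

\emph{Step I: flatness.} By Proposition \ref{prop.DY}(i), $\chi\to\chi_\infty$ in $L^1_{\loc}(B_1)$. Also $v\to v_\infty\ge0$ uniformly, with $\nabla v_\infty=\chi_\infty e_2$ and $v_\infty(0)=0$. So $v_\infty=\chi_\infty=0$ for $y<0$. By Lemma \ref{lem.density}, $\chi_\infty$ does not vanish identically near $0$. Hence $v_\infty>0$ and $\chi_\infty=1$ for $y>0$, that is, $v_\infty=y^+$. By Lemma \ref{lem.density} again, $v$ eventually vanishes on compact subsets of $B_1\cap\{y<0\}$. This proves the last assertion.

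\emph{Step II: linearization.} Let $w=y+c$, with $c\to0$ chosen so that $Y=v-w$ has mean zero on a fixed disc in $B_1^+=B_1\cap\{y>0\}$. By interior estimates, $\cE^{-1/2}Y\to\hat Y$ in $C^1_{\loc}(B_1^+)$, and $\int_{B_1^+}|\nabla\hat Y|^2\le1$. The vector $(f(P)+\lambda)e_2-P_2f_P(P)$ vanishes at $P=e_2$ and has derivative $-f_{PP}(e_2)$ there. Thus \eqref{eq.S} with $\xi=\zeta e_2$ and $\omega=0$ gives
\[
\int\chi f_{PP}(e_2)\nabla Y\cdot\nabla\zeta=O(\cE)\qquad\text{for all }\zeta\in C_c^1(B_1).
\]
So $\hat Y$ is harmonic with zero Neumann data, and it extends evenly to $B_1$.

\emph{Step III: no concentration.} Let $\zeta=\zeta_1(x)\zeta_2(y/\tau)$, with $\tau$ small. Here $\zeta_1=1$ on $[-\frac12,\frac12]$ and $\zeta_2=1$ on $[-1,1]$, with supports in $(-\frac34,\frac34)$ and $(-2,2)$. In the fluid, $\zeta_y$ is supported in $T=\{|x|<\frac34,\ \tau<y<2\tau\}$. From $\int\partial_y(vY^2\zeta^2)=0$ we obtain
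\[
\int\chi\zeta^2Y^2=-\int\chi\zeta^2Y(Y+2v)Y_y-2\int vY^2\zeta\zeta_y.
\]
Eventually $|Y|+v+|w|\le C\tau$ on the fluid part of $\supp\zeta$. Hence
\[
\int\chi\zeta^2Y^2\le C\tau^2\cE+C\int_TY^2\le C\tau\cE.
\]
Now use \eqref{eq.rel} with $\omega=\zeta^2$ and $\xi=\omega we_2$. The main part of \eqref{eq.Q} is
\[
\omega(3Y_x^2+Y_y^2)+O(|w||\nabla\omega|)|\nabla Y|^2+2Y\nabla Y\cdot\nabla\omega.
\]
The factor $|w||\nabla\omega|$ is $O(1)$ on $T$ and $O(\tau)$ elsewhere in the fluid, and $\hat Y_y=O(\tau)$ on $T$. Therefore $\limsup\cE^{-1}\int\chi\zeta^2|\nabla Y|^2\le C\sqrt\tau$. It follows that $\cE^{-1/2}\chi\nabla Y\to\chi_{\{y>0\}}\nabla\hat Y$ strongly in $L^2(B_{1/2})$.

Finally, $|\nabla\hat Y-\hat Y_x(0)e_1|\le C\theta$ in $B_\theta$ with an absolute $C$. Taking the unit vector parallel to $(\cE^{1/2}\hat Y_x(0),1)$ gives $\cE(z_0,\theta\rho)\le(C\theta^2+\theta^{1/2}+o(1))\cE$. A small $\theta$ proves the lemma.
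\end{proof}

We call the windows $(z_k,\rho_k,\sqrt{\rho_k})$ \emph{natural} if $\Pi\ni z_k\to0$ and $\rho_k\to0$. In them $\lambda\to y$ and $|\nabla v|^2\le C_0y^+$.

\begin{proposition}\label{prop.reg}
Suppose that in natural windows $v\to v_\infty$ in $W^{1,2}_{\loc}$ and $\chi\to\chi_{\{v_\infty>0\}}$ in $L^1_{\loc}$, where $v_\infty=u_{\st}$ or $v_\infty=q(y-q^2)^+$ with $q>0$. Then the following hold locally, away from the origin in the first case. The free boundary of $v$ consists of $C^1$ curves with the fluid on one side, one near each line or ray of $\partial\{v_\infty>0\}$, and converging to it in $C^1$. Moreover, $\nabla v-\nabla v_\infty\to0$ uniformly in the fluid, where $\nabla v_\infty$ is extended continuously from $\{v_\infty>0\}$.
\end{proposition}

\begin{proof}
Away from $\partial\{v_\infty>0\}$ this follows from interior estimates and Lemma \ref{lem.density}. Near a point of that boundary with inner normal $e_0$, the excess at a small fixed scale is eventually as small as we wish, at all free boundary points $z$ of $v$. By Lemma \ref{lem.excess} it decays geometrically. By Lemma \ref{lem.density} the minimizing directions then converge to a unit vector $e(z)$, which is H\"older continuous in $z$ and as close to $e_0$ as we wish.

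Flatness at all scales shows that the free boundary lies in a Lipschitz graph in the direction $e_0$ and has normal $e(z)$ at $z$. It is the whole graph, because each line in the direction $e_0$ passes from air to fluid. For a fluid point, apply the interior gradient estimate at the scale of its distance to the nearest free boundary point $z$. It shows that $\nabla v$ is close to $\sqrt y\,e(z)$ there.
\end{proof}

\section{Degenerate stagnation points: the nodal rays}\label{sec.nodal}

In this section and the next we assume \eqref{eq.flat}, and we put
\[
U(r)=A(r)/r,\qquad\delta(r)=U(r)^2/r.
\]
Taking traces in \eqref{eq.flat} gives $A(tr)/A(r)\to t^N$. Thus $A$, $U$ and $\delta$ are regularly varying at $0$, with indices $N$, $N-1$ and $2N-3$. We use Potter's bounds \cite[Theorem 1.5.6]{BGT}, for example $A(tr)\le2t^{N-1/4}A(r)$ for $t\le1$ and small $r$.

\subsection{The air in deep windows}
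Consider a window with $\rho\le y_0/2$, and put $Q^2=y_0/U^2$. In $B_1$ we have
\[
c\,Q^2\le\lambda\le CQ^2,\qquad|\nabla\lambda|\le C\lambda,\qquad|\nabla v|\le CQ,\qquad Q|D\chi|\le C\mu.
\]
Write $m(E)=\int_E\lambda(1-\chi)$. The relative isoperimetric inequality gives
\begin{equation}\label{eq.iso}
m(E)\le C\mu(E)^2\quad\text{if $E$ is a disc or square that is at most half air.}
\end{equation}

\begin{lemma}\label{lem.log}
Fix $C_1$, $K$ and $s<1$. If $m(B_1)\le C_1$ and $Q$ is large enough, then
\[
m(B_s)\le\frac C{\log Q}\int_{B_1\cap\{|\nabla v|>K\}}|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
Around each density point of the air in $B_s$, take the largest square $D\subset B_1$ in which the air has volume fraction $1/Q$. Its side is $O(Q^{-1/2})$. By Vitali's lemma there is a subfamily with the $2D$ disjoint and the $10D$ covering these points. By maximality, $m(10D)\le CQ|D|$. It therefore suffices to show
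\begin{equation}\label{eq.loggain}
\int_{2D}|\nabla v|^2\ge cQ\log Q\,|D|,
\end{equation}
since the set $\{|\nabla v|\le K\}$ contributes at most $4K^2|D|$.

Rescale so that $D$ has side $1$. If $4^j\le Q/2$, each dyadic subsquare of generation $j$ is at most half air. Summing \eqref{eq.iso} over these subsquares gives
\[
Q\le C(\mu\otimes\mu)\{(z,z')\in D\times D:|z-z'|\le2^{1-j}\}.
\]
Now sum over $j$. The Green function of $2D$ is at least $c\log(4/|z-z'|)$ on $D\times D$, so $Q\log Q\le C\|\mu|_D\|^2_{H^{-1}(2D)}$. For $\varphi\in H^1_0(2D)$ we have $\int|\varphi|\,d\mu\le C\|\nabla v\|_{L^2(2D)}\|\nabla\varphi\|_2$. This proves \eqref{eq.loggain}.
\end{proof}

A sequence of windows $(z_k,\rho_k,U(r_k))$ is \emph{deep} if $r_k\to0$, $|z_k|\le Cr_k$, $\rho_k\le y_k/2$ and $Q\to\infty$. Then $\eps=O(r)$ and $\log Q=O(|\log r|)$.

\begin{lemma}\label{lem.zero}
Suppose that in deep windows $v\to v_\infty$ in $W^{1,2}(B_1)$, where $v_\infty$ is harmonic and positive and $\nabla v_\infty\ne0$. Then on compact subsets $v$ is eventually positive, is bounded in $C^{2,\alpha}$ for every $\alpha<1$, and converges in $C^2$.
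\end{lemma}

\begin{proof}
\emph{Step I: force balance.} Consider any subdisc, rescaled to $B_1$. Let $c\le|P|\le C$ and $Y=v-P\cdot z$. Suppose that $X=\|\nabla Y\|_1$ and $\eps'=r\int_{B_1}(1+|\nabla v|^2)$ are small. We have $\Delta Y=\mu+\dv F$ with $F=(1-a)\nabla v$. So $\mu(B_{1/2})\le C(X+\eps')$, and $m(B_{1/2})\le C(X^2+\eps')$ by \eqref{eq.iso}. Take $\xi=\zeta P$ in \eqref{eq.stat}, with $\zeta\in C_c^\infty(B_{1/2})$:
\[
-2|P|^2\int\nabla Y\cdot\nabla\zeta+\int\bigl(|\nabla Y|^2\dv\xi-2\nabla Y\cdot D\xi\nabla Y\bigr)=O\bigl(m(B_{1/2})+\eps'\bigr).
\]
The second integrand is a linear combination of the real and imaginary parts of $(\partial Y)^2$. Lemma \ref{lem.cancel} therefore gives $\mu(B_{1/4})\le C(X^2+\eps')$. Hence $v$ is within $C(X^2+\eps')$ of a harmonic function in $W^{1,1}(B_{1/4})$.

\emph{Step II: iteration.} Let $z$ range over a compact set, and let $X(t)$ be the minimum over $P$ of the mean of $|\nabla v-P|$ on $B_t(z)$. For a small fixed $\theta$, Step I gives
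\[
X(\theta t)\le\tfrac12X(t)+Crt^{-2},
\]
as long as $X(t)$ and $rt^{-2}$ are small and the minimizer stays near $\nabla v_\infty(z)$. Start at a small fixed scale and stop at $t_0=r^{1/3}$. The values of $X$ at these scales have a small sum, so the conditions persist. In particular $\mu(B_t(z))\le Ct$ for $t\ge t_0$. For $t<t_0$ we have $\mu(B_t(z))\le C\min(t_0,Qt)$. Moreover $\mu\to0$ on compact sets and $t_0\log Q\to0$. Hence, for $s<1$,
\[
\sup_{z\in B_s}\int_0^2\mu(B_t(z)\cap B_s)\,\frac{dt}t\to0.
\]
Regard $a$ as a measurable coefficient. The Green function of $\dv(a\nabla\,\cdot\,)$ in $B_s$ is at most $C\log(4/|z-z'|)$ \cite{LSW}. So $v$ is uniformly close to the solution of $\dv(a\nabla H)=0$ with the same boundary values, and $H\to v_\infty$ locally uniformly. Thus $v>0$ on compact subsets. The $W^{2,p}$ and Schauder estimates, with \eqref{eq.small}, give the rest.
\end{proof}

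\subsection{A conservation law along nodal lines}
In the original variables define
\[
\cF=\{z:|\nabla u(z)|>2U(|z|)\},\qquad\nu=|\nabla u|^2\chi_{\cF}\,dz.
\]
In a window, $\nu=|\nabla v|^2\chi_\cF\,dz$. Let $n_*$ and $b_*$ be the rescaled $n$ and $b$ with $|h|$ replaced by $\min(|h|,20)$.

\begin{lemma}\label{lem.comp}
In deep windows, suppose that $\{|\nabla v|>3\}\subset\cF$ and $\int_{B_1}|\nabla v|^2+m(B_1)\le C$. Then there is a solution $\tilde h$ of $\bar\partial\tilde h=\partial n_*(\tilde h)+b_*(\tilde h)$ in $B_1$, bounded in $W^{1,4}_{\loc}(B_1)$, such that
\[
\int_{B_1}\min(|h-\tilde h|^2,1)\le C\bigl(m(B_1)+r\nu(B_1)\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq.nb}, the rescaled $n$ and $b$ are $Cr$-Lipschitz in $h$. Write \eqref{eq.hopf} as
\[
\bar\partial h=\partial(n_*(h)+S_1)+b_*(h)+S_0,\qquad\|S_0\|_1+\|S_1\|_1\le C\beta,\quad\beta=m(B_1)+r\nu(B_1).
\]
All sources are extended by zero outside $B_1$. By the weak type estimate, $d_0=\fB S_1+\fC S_0$ satisfies $\int_{B_1}\min(|d_0|^2,1)\le C\beta$. The map
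\[
d\mapsto d_0+\fB\bigl(n_*(h)-n_*(h-d)\bigr)+\fC\bigl(b_*(h)-b_*(h-d)\bigr)
\]
is a contraction of $L^2(B_1)$. Its fixed point satisfies $\|d-d_0\|_2\le Cr\|\min(|d|,1)\|_2$, so $\|d-d_0\|_2^2\le C\beta$. Then $\tilde h=h-d$ solves the equation and obeys the estimate.

The holomorphic function $\tilde h-\fB n_*(\tilde h)-\fC b_*(\tilde h)$ is bounded in $L^{1/2}(B_1)$, hence locally bounded. So $\tilde h$ is bounded in $L^4_{\loc}$. For a cutoff $\zeta$,
\[
\zeta\tilde h=\fB(\zeta n_*(\tilde h))+\fC\bigl(\tilde h\bar\partial\zeta-n_*(\tilde h)\partial\zeta+\zeta b_*(\tilde h)\bigr).
\]
Take difference quotients in $L^4$ and absorb the term with the small Lipschitz constant. This bounds $\zeta\tilde h$ in $W^{1,4}$.
\end{proof}

Call a deep sequence \emph{regular} if $v$ is bounded in $W^{1,2}(B_1)$, $\nu(B_1)\to0$, and there is a holomorphic $h_\infty$ with $\frac12\le|h_\infty|\le2$ such that
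\[
h\to h_\infty\ \text{ in measure},\qquad U(|z_k+\rho_kz|)/U(r_k)\to|h_\infty|^{1/2}\ \text{ uniformly}.
\]

\begin{proposition}\label{prop.cons}
Along a subsequence of a regular sequence, $v\to|w_\infty|$ in $W^{1,2}_{\loc}(B_1)$, where $w_\infty$ is harmonic and $4(\partial w_\infty)^2=h_\infty$. Let $\Gamma=\{w_\infty=0\}$ and $M=\nu(B_1)$.
\begin{enumerate}[(i)]
\item The measure $\nu$ eventually vanishes on each compact subset of $B_1\setminus\Gamma$.
\item If $M=0$, then locally $v=|w|$, where $w$ solves the interior equation and $w\to w_\infty$ in $C^2$.
\item If $M>0$, then on each component of $\Gamma$ every weak limit of $\nu/M$ in $B_1$ is a constant multiple of $|\nabla w_\infty|\cH^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on concentric discs of radius arbitrarily close to $1$, which we shrink finitely many times.

\emph{Step I: a smooth flow.} The area of the air tends to zero, so $m$ is bounded by \eqref{eq.iso}. Lemma \ref{lem.log} then gives $m=o(1)M$. By Lemma \ref{lem.comp},
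\begin{equation}\label{eq.oM}
\int\min(|h-\tilde h|^2,1)=o(1)M,\qquad\tilde h\to h_\infty\text{ uniformly}.
\end{equation}
Define $P\in W^{1,4}$ by $a(|P|^2,y)(P_1-iP_2)^2=\tilde h$. The equation for $\tilde h$ reads
\[
\sum_jf_{P_j}(P)(\partial_iP_j-\partial_jP_i)=P_i\dv f_P(P),\qquad i=1,2.
\]
The left side is orthogonal to $P\ne0$ and the right side is parallel to it, so both vanish. Thus $P=\nabla w$ for a solution $w$ of the interior equation. By Schauder estimates $\nabla w$ converges in $C^1$.

Choose $\sigma(z)=\pm1$ to minimize $|Z|$, where $Z=\sigma\nabla v-\nabla w$. Then $|h-\tilde h|\ge c|Z|\max(|Z|,1)$. On $\cF$ we have $|h-\tilde h|\ge c$, and off $\cF$ the gradient is bounded. So \eqref{eq.oM} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq.Z}
|\cF|+\int_{\cF}|\nabla v|+\int_{\cF^c}|Z|^2=o(1)M,\qquad\int|Z|^2\le CM.
\end{equation}

\emph{Step II: the difference $\Theta=\sigma v-w$.} Fix the additive constant in $w$ so that $\Theta$ has mean zero. The subsolution $v$ is bounded, hence so is $\Theta$. Insert $\sigma v=w+\Theta$ and $\sigma\nabla v=\nabla w+Z$ into the identities $\dv(vf_P(\nabla v))=f_P(\nabla v)\cdot\nabla v$ and $\dv(v\nabla^\perp v)=0$. This gives
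\[
\dv(\Theta J)=\dv O(|Z|)+O(|Z|+|Z|^2),\qquad\dv(\Theta\nabla^\perp w)=\dv O(|Z|).
\]
The fields $J$ and $\nabla^\perp w$ form a divergence free $C^1$ frame. Expanding a field $V\in H^1_0\cap L^\infty$ in this frame, we get
\[
\Bigl|\int\Theta\dv V\Bigr|\le C\sqrt M\,\|V\|_{H^1}+CM\|V\|_\infty.
\]
Bogovski\u\i's solution of $\dv V=\Theta$ \cite[Section III.3]{Ga} has $\|V\|_{H^1}\le C\|\Theta\|_2$. It also has $\|V\|_\infty\le C\|\Theta\|_\infty$, since its kernel is $O(|z-z'|^{-1})$. Hence $\|\Theta\|_2^2\le CM$.

This proves the convergence $v\to|w_\infty|$ and assertion (ii). Lemma \ref{lem.zero} gives $C^1$ convergence off $\Gamma$. This proves (i), and shows that $\sigma$ is locally constant and $Z=\nabla\Theta$ off $\Gamma$.

\emph{Step III: isotropy.} Let $O$ be the set where the maximal function of $|\nabla v|$ exceeds $10$. Then $|O|\le C\int_\cF|\nabla v|=o(M)$. Cover $O$ by Whitney discs $D_i$, with a subordinate partition of unity, so that the discs $2D_i\subset O$ have bounded overlap. The mean of $|\nabla v|$ on $2D_i$ is bounded. Apply Lemma \ref{lem.cancel} to $v$ on each $2D_i$ and sum. For a test function $\varphi$ this gives
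\[
\Bigl|\int_O\varphi(\partial v)^2\Bigr|\le C|O|+Cr\int_O|\nabla v|^2=o(M).
\]
The set $O\triangle\cF$ has measure $o(M)$, and $\nabla v$ is bounded on it. Together with \eqref{eq.Z} we conclude that
\begin{equation}\label{eq.isotropy}
M^{-1}Z\otimes Z\,dz\rightharpoonup\tfrac12I\,\nu_\infty,\qquad\text{where }\nu_\infty=\lim\nu/M.
\end{equation}

\emph{Step IV: conservation.} Let $\phi$ be the velocity potential, defined by $J=\nabla^\perp\phi$. Near a point of $\Gamma$ the pair $(\phi,w)$ is a $C^2$ coordinate system. For a smooth $\zeta$ with small support, take
\[
\xi=\zeta(\phi)\,\partial_\phi-\zeta'(\phi)\,w\,\partial_w,\qquad\omega=-\zeta'(\phi),
\]
both multiplied by a cutoff in $w$ that equals $1$ near $0$. Then $\xi\cdot\nabla w=\omega w$. Near $\Gamma$ we have $J^*=\nabla^\perp(\xi\cdot\nabla\phi)+\omega J=0$ and $J\cdot\nabla\omega=0$.

Since $\cS$ is even, we may expand $\cS(\nabla v,v)$ by \eqref{eq.point} with $s=\Theta$. The linear terms vanish near $\Gamma$ and equal $\dv(\Theta J^*)$ elsewhere, so their integral is zero. Hence \eqref{eq.S} gives
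\[
\int\cQ(Z,\Theta)=\int(1-\chi)\dv(\lambda\xi)=o(M).
\]
By Step II and \eqref{eq.Z}, $\int|\Theta||Z|=o(M)$. Now \eqref{eq.Q} and \eqref{eq.isotropy} give $\int\zeta'(\phi_\infty)\,d\nu_\infty=0$. So $\nu_\infty$ is locally a constant multiple of $|d\phi_\infty|=2|\nabla w_\infty|\cH^1$ on $\Gamma$.
\end{proof}

\subsection{Nonexistence of bubbles}
Fix $1\le j\le N-1$, and put $e=e^{ij\pi/N}$ and $\kappa=1/(100N)$. By \eqref{eq.flat}, the windows $(z_k,\rho_k,U(|z_k|))$ are regular along subsequences if $z_k\to0$, $z_k/|z_k|\to e$ and $c\le\rho_k/|z_k|\le3\kappa$. In them $\Gamma$ is the diameter parallel to $e$. Since $\nu$ might vanish to infinite order at $0$, we also need smaller windows.

\begin{lemma}\label{lem.smallscale}
Let $z_k\in\supp\nu$, $r_k=|z_k|\to0$, $z_k/r_k\to e$ and $t_k/r_k\to0$. Suppose that
\begin{equation}\label{eq.adm}
\nu(B_t(z_k))\le C(t/r_k)^3\,\nu(B_{\kappa r_k}(z_k))\quad\text{for }t_k\le t\le\kappa r_k.
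\end{equation}
Then the windows $(z_k,t_k,U(r_k))$ are regular, and $v\to|e^\perp\cdot z|$ in them.
\end{lemma}

\begin{proof}
Work in the window $(z_k,\kappa r_k,U(r_k))$, where $M=\nu(B_1)\to0$. Consider the dyadic radii $t=2^{-i}\le\frac12$ covered by \eqref{eq.adm}. If $m(B_t)\le t^2$, then Lemma \ref{lem.log} gives $m(B_{t/2})\le\nu(B_t)\le CMt^3$. By induction $m(B_t)\le CMt^3$ at all these radii. The mean of $|\nabla v|^2$ over $B_t$ is bounded as well.

Lemma \ref{lem.comp} thus gives functions $\tilde h_i$ on $B_{2^{-i}}$, which after rescaling are uniformly bounded in $C^{1/2}_{\loc}$. The mean of $\min(|h-\tilde h_i|^2,1)$ over $B_{2^{-i}}$ is $O(M2^{-i})$. By interpolation, $|\tilde h_{i+1}-\tilde h_i|\le C(M2^{-i})^{1/6}$ on $B_{2^{-i-2}}$. These bounds are summable, and $\tilde h_1\to h_\infty$ uniformly near $0$. So at any such scales $t\to0$, the rescaled $h$ tends in measure to the constant $h_\infty(0)$.

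It remains to bound $\bar v(t)$, the mean of $v/t$ over $B_t$. Whenever $t\to0$ and $\bar v(t)$ stays bounded, the windows are regular, with limit $|e^\perp\cdot z+c|$. Since $0\in\supp\nu$, Proposition \ref{prop.cons}(i) forces $c=0$, so $\limsup\bar v(t)\le1$. For fixed $t$, \eqref{eq.flat} gives $\limsup\bar v(t)\le2$. Hence $\bar v$ eventually omits the value $3$ in the whole range. By continuity $\bar v<3$ there.
\end{proof}

\begin{theorem}\label{thm.nodal}
Near $0$, the zero set of $u$ in the sector $|\arg z-j\pi/N|<\pi/(2N)$ is an arc $\Gamma_j$ as in Definition \ref{def.types}(b).
\end{theorem}

\begin{proof}
It suffices to show that $\nu$ vanishes in this sector near $0$. Proposition \ref{prop.cons}(ii) and Lemma \ref{lem.zero} then show that, in each small dyadic annulus, the zero set is one arc which after rescaling is $C^1$-close to the ray.

If not, there are points $z_k\to0$ of the sector at which $\nu$ has positive density. By Lemma \ref{lem.zero}, $z_k/r_k\to e$, where $r_k=|z_k|$. Let $t_k$ be the largest $t\in\{4^{-i}\kappa r_k:i\ge1\}$ with
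\[
\nu(B_{4t}(z_k))\le64\,\nu(B_t(z_k)).
\]
It exists because the density is positive, and its maximality gives \eqref{eq.adm}.

We join $z_k$ to the origin by a chain of discs. For $0<\tau<1$ let $l(\tau)=\kappa\min(\tau,1-\tau)$, and set
\[
D(\tau)=B_{l(\tau)r_k}\bigl((1-\tau)z_k\bigr),\qquad L(\tau)=\int_{1-\tau-l(\tau)}^{1-\tau+l(\tau)}s^{N-1}ds,\qquad\Psi(\tau)=\frac{\tau}{1-\tau}\,\frac{\nu(D(\tau))}{L(\tau)}.
\]
Put $\tau_0=t_k/r_k$. Along subsequences, the discs $B_{4t_k}(z_k)$ and $3D(\tau)$, for any choice of $\tau=\tau(k)\in[\tau_0,1)$, give regular windows in which $\Gamma$ is the diameter parallel to $e$. This follows from \eqref{eq.flat} if the radius is comparable to the distance from $0$, and from Lemma \ref{lem.smallscale} otherwise. By Proposition \ref{prop.cons}(iii) and the choice of $t_k$,
\begin{equation}\label{eq.start}
\nu(D(\tau_0))\ge c\,\nu(B_{4t_k}(z_k))>0.
\end{equation}

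For fixed $k$ and $\tau\to1$ we have $\nu(D(\tau))\le CA((1-\tau)r_k)^2=O((1-\tau)^{2N-1/2})$. Hence $\Psi(\tau)=O((1-\tau)^{N-3/2})\to0$, and $\Psi$ attains its maximum on $[\tau_0,1)$ at some $\tau$.

By Proposition \ref{prop.cons}(i), $\supp\nu\cap2D(\tau)$ is covered by boundedly many discs $D(\tau')$ with $|\tau'-\tau|\le3l(\tau)$. Those with $\tau'\ge\tau_0$ have mass at most $C\nu(D(\tau))$, by maximality. Those with $\tau'<\tau_0$ lie in $B_{4t_k}(z_k)$ and occur only if $\tau\le2\tau_0$, so they obey the same bound by \eqref{eq.start}. Thus $\nu(2D(\tau))\le C\nu(D(\tau))$, and the limit measure in the windows $2D(\tau)$ is nonzero.

Let $\tau'=\tau+l(\tau)/2$. Proposition \ref{prop.cons}(iii) gives
\[
\nu(D(\tau'))/L(\tau')=(1+o(1))\,\nu(D(\tau))/L(\tau).
\]
Therefore $\Psi(\tau')\ge(1+\kappa/2-o(1))\Psi(\tau)$, which contradicts maximality.
\end{proof}

\section{Degenerate stagnation points: the free surface}\label{sec.surface}

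By symmetry it suffices to study the sector $\cC=\{0<\arg z<1/(4N)\}$. We call $(0,r,U(r))$ the \emph{window at scale $r$}, and write $\delta=\delta(r)$. In this window $\lambda\approx y/\delta$. Estimates in it are locally uniform in $\overline\cC\setminus\{0\}$ as $r\to0$. By Lemma \ref{lem.zero}, the air in $\cC$ lies within distance $o(1)$ of $\Pi$.

\subsection{A comparison flow and the wave energy}
Fix $\alpha=7/8$. The following lemma provides a smooth flow that satisfies Bernoulli's condition up to a small error. It is proved in Appendix \ref{app.B}.

\begin{lemma}\label{lem.back}
Near $0$ there are a solution $w$ of the interior equation in $\cC$, equal to $u$ on the slanted side, and a function $q(x)>0$, with the following properties. Rescale $w$ like $u$, and $q$ as $q(rx)/U(r)$. In the window at scale $r$, $w$ is bounded in $C^{2,\alpha}$, and
\[
w\to W\ \text{in }C^2,\qquad q\to x^{N-1}\ \text{in }C^1,\qquad w(x,0)=-\delta(q^3+o(1)),\qquad w_x=O(\delta+y).
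\]
Moreover $\delta G=\varkappa\,(w/q+\varrho)$, where $\|\varkappa-1\|_{C^1}=O(r)$ and
\begin{equation}\label{eq.rho}
|\varrho|+|\varrho_x|+(\delta+y)|\varrho_y|\le C(\delta+y)^{1+\alpha}.
\end{equation}
\end{lemma}

In particular $w_y\ge c$, and $w$ vanishes at depth $\delta(q^2+o(1))$. Let $Y=v-w$ and $\chi_0=\chi_{\{w>0\}}$. Define the potential energy and the wave energy by
\[
\fp=\frac{|\chi-\chi_0|\,|w|}{\delta q},\qquad\fe=\frac\chi2(Y_x^2+3Y_y^2)+\fp,\qquad\bar\fe(x)=\int\fe(x,y)\,dy.
\]
Integrals are taken over $\cC$. The same formulas without the factor $\delta$ define these densities in the original variables, where they are $U(r)^2$ times larger.

\begin{lemma}\label{lem.est}
The following hold in the window at scale $r$.
\begin{enumerate}[(i)]
\item On vertical lines, $\displaystyle\int\frac{(v-w^+)^2+\chi Y^2}{(\delta+y)^2}\,dy\le C\bar\fe(x)$.
\item For intervals $I\Subset I'\Subset(0,\infty)$ and large $L$, $\displaystyle\int_{\{x\in I,\,y>L\delta\}}\fp\le\frac C{\log L}\int_{\{x\in I'\}}\chi|\nabla Y|^2$.
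\item Let $(\xi,\omega)$ be Lipschitz and supported in a fixed compact subset of $\overline\cC$ that avoids the closed slanted side. Suppose that $\xi\cdot\nabla w=\omega w$ and
\[
|\xi_1|+|\xi_2|/(\delta+y)+|D\xi|+|\omega|+(\delta+y)|\nabla\omega|\le M(x).
\]
Then
\begin{equation}\label{eq.master}
\begin{split}
&\int\chi\bigl(|\nabla Y|^2(\dv\xi+2\omega)-2\nabla Y\cdot D\xi\nabla Y+2Y\nabla Y\cdot\nabla\omega\bigr)\\
&\qquad-\int\fp\Bigl(\dv\xi+\omega-\xi_1\frac{q'}q\Bigr)=O\Bigl(\int M\bigl(o(1)\bar\fe+\delta^{11/8}\,\bar\fe^{\,1/2}\bigr)dx\Bigr).
\end{split}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $w_y\ge c$, the length $d(x)=\int|\chi-\chi_0|\,dy$ satisfies $d^2\le C\delta\bar\fe$. The function $v-w^+$ vanishes on $\Pi$, and its $y$-derivative is $\chi Y_y+(\chi-\chi_0)w_y$. Apply Hardy's inequality to the first term. The second contributes at most $Cd^2/\delta$. Finally $Y=v-w^++w^-$, and $\chi(w^-)^2/\delta^2\le C\fp$.

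(ii) The subsolution $v$ is locally bounded and vanishes for $y\le0$. In the fluid it solves a uniformly elliptic nondivergence equation with bounded drift. The exterior sphere barrier therefore gives $v\le Cy$. By Caccioppoli's inequality, $\mu(B_{y/2}(z))\le Cy$. Put $Q^2=y/\delta\ge L$. By the relative isoperimetric inequality, the volume fraction of the air in $B_{y/2}(z)$ is either at most $C/Q^2$ or at least $1-C/Q^2$. It is continuous in $z$ and vanishes at a small fixed depth, so the first case always holds. Thus Lemma \ref{lem.log} applies in these discs, with $K=2\sup|\nabla w|$. For $y>L\delta$ we have $\fp\le C\lambda(1-\chi)$, and $|\nabla v|\le2|\nabla Y|$ where $|\nabla v|>K$. Sum over a Whitney covering.

(iii) The field $\xi$ is tangent to $\{w=0\}$, so $\int\chi_0\dv(G\xi)=0$. By Lemma \ref{lem.back},
\[
\delta\dv(G\xi)=\frac wq\Bigl(\dv\xi+\omega-\xi_1\frac{q'}q\Bigr)+O\bigl(M(r|w|+(\delta+y)^{1+\alpha})\bigr).
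\]
Where $\chi\ne\chi_0$ we have $y=o(1)$, so $(\delta+y)^{1+\alpha}\le C\delta^{1+\alpha}+o(1)|w|$. Also $(\chi-\chi_0)w=-\delta q\fp$ and $\delta^\alpha d\le C\delta^{11/8}\bar\fe^{\,1/2}$. Now use \eqref{eq.rel}, \eqref{eq.Q} and (i).
\end{proof}

\subsection{Decay of the wave energy}
A disturbance of size $\delta$, such as a Stokes crest, would carry energy of order $\delta^2$. The next estimate is stronger than that.

\begin{proposition}\label{prop.energy}
In the window at scale $r$, $\int_{1/2}^2\bar\fe\,dx\le C\delta^{5/2}$.
\end{proposition}

\begin{proof}
In the original variables let $\Phi(r)=\int_{\cC\cap\{x<r\}}\fe/x$. By Lemma \ref{lem.est}(ii), the wave energy is locally bounded in every window. Hence $\Phi(r)\le CA(r)^2/r=o(r^2)$. We must show that $\Phi/(U^4\delta^{3/2})$ is bounded. Suppose it is not.

\emph{Step I: choice of scales.} Let $\ell^*=\limsup_{r\to0}\Phi/U^4$. If $0<\ell^*<\infty$, take $r_k\to0$ realizing this limit. Otherwise put $V=U^4$ if $\ell^*=\infty$, and $V=U^4\delta^{3/2}$ if $\ell^*=0$, and let $r_k$ maximize $\Phi(r)/(V(r)+r^2/k)$ on a fixed small interval $(0,r_0]$. The maxima tend to infinity, so $r_k\to0$.

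We work in the windows at scale $r_k$ and put $E=\int_0^1\bar\fe\,dx/x=\delta\,\Phi(r_k)/U(r_k)^4$. In all cases
\begin{equation}\label{eq.peak}
\begin{gathered}
E/\delta\to\ell^*,\qquad E/\delta^{5/2}\to\infty,\\
\frac{\Phi(tr_k)}{\Phi(r_k)}\le Ct^2\quad(t\le1),\qquad\limsup_k\frac{\Phi(tr_k)}{\Phi(r_k)}\le t^\beta\quad(t\ge1).
\end{gathered}
\end{equation}
Here $\beta<7N$, and $\beta=4N-4$ if $\ell^*>0$. In particular $\delta^{11/8}E^{1/2}=o(E)$. So the right side of \eqref{eq.master} is $o(E)$ whenever $\int M\le C$ and $\int M\bar\fe\le CE$.

Let $\sX$, $\sK$ and $\sP$ be the weak limits on $(0,\infty)$ of the vertical integrals of $\chi Y_x^2/E$, $\chi Y_y^2/E$ and $\fp/E$. Put $\sE=\frac12(\sX+3\sK)+\sP$. By \eqref{eq.peak},
\begin{equation}\label{eq.mass}
\sE((0,t))\le Ct^3\quad(t\le1),\qquad1\le\int_{(0,t)}\frac{d\sE}x\le t^\beta\quad(t>1).
\end{equation}

\emph{Step II: the energy lies at depth $O(\delta)$.} Away from $\Pi$, $Y$ solves a linear elliptic equation and vanishes on the slanted side. So $E^{-1/2}Y$ converges there in $C^1$ to a harmonic function $\hat Y$. By Lemma \ref{lem.est}(i), $\hat Y/y$ is locally square integrable up to $\Pi$. Thus $\hat Y$ vanishes on both sides of $\cC$. By \eqref{eq.mass} it tends to $0$ at the origin and is $O(|z|^{4N})$ at infinity. The first homogeneous harmonic function vanishing on $\partial\cC$ has degree $4\pi N$, so $\hat Y=0$. Hence the energy in $\{y>s\}$ is locally $o(E)$ for each $s>0$. From now on all test pairs carry a fixed cutoff in $y$ that equals $1$ near $\Pi$. The cutoff causes errors $o(E)$.

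Take $\omega=\zeta(x)\vartheta(y)$ and $\xi=\omega we_2/w_y$ in \eqref{eq.master}. Using Lemma \ref{lem.est}(i) for the term $Y\nabla Y\cdot\nabla\omega$, we obtain
\begin{equation}\label{eq.vert}
\int\omega\bigl(\chi(3Y_x^2+Y_y^2)-2\fp\bigr)=O\bigl(\sup\,(\delta+y)|\vartheta'|\bigr)E+o(E).
\end{equation}
Let $\vartheta$ increase logarithmically from $0$ at $\sqrt L\,\delta$ to $1$ at $L\delta$. With Lemma \ref{lem.est}(ii), this gives for compact intervals $I$
\begin{equation}\label{eq.deep}
\limsup\frac1E\int_{\{x\in I,\ y>L\delta\}}\fe\le\frac{C}{\log L}.
\end{equation}
The choice $\vartheta=1$ gives
\begin{equation}\label{eq.virial}
3\sX+\sK=2\sP.
\end{equation}
The potential energy in $\{y<L\delta\}$ is $O(L^2\delta)$. If $\ell^*=\infty$, then \eqref{eq.deep} gives $\sP=0$, and \eqref{eq.virial} gives $\sE=0$. This contradicts \eqref{eq.mass}. Hence $E\le C\delta$.

\emph{Step III: the momentum flux.} Take $\omega=0$ and
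\begin{equation}\label{eq.horiz}
\xi=\zeta(x)\,(1,-w_x/w_y).
\end{equation}
On $\Pi$ the limit of $D\xi$ is diagonal, with entries $\zeta'$ and $-(N-1)\zeta/x$. Put $\sR=\sK-\sX-\sP$. Then \eqref{eq.master} gives
\[
\int\zeta'\,d\sR+(N-1)\int\frac\zeta x\,d(\sK-\sX+2\sP)=0.
\]
By \eqref{eq.virial}, $\sK-\sX+2\sP=\sE=4\sR+12\sX$. So $\sR$ is a nondecreasing function, and
\begin{equation}\label{eq.ode}
\sR'=(N-1)\,\sE/x,\qquad(x^{4-4N}\sR)'=12(N-1)x^{3-4N}\,\sX\ge0.
\end{equation}
Since $|\sR|\le C\sE$ as measures, \eqref{eq.mass} gives $\sR(0^+)=0$, and therefore
\begin{equation}\label{eq.Rpos}
N-1\le\sR(x)\le(N-1)x^\beta\quad\text{for }x>1.
\end{equation}
If $\ell^*>0$, then $\beta=4N-4$. In that case \eqref{eq.ode} and \eqref{eq.Rpos} force $x^{4-4N}\sR$ to be constant on $(1,\infty)$, so $\sX=0$ there. If $\ell^*=0$, then $E=o(\delta)$. In both cases
\begin{equation}\label{eq.noX}
\int_{\{2<x<5\}}\chi Y_x^2=o(\delta).
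\end{equation}

\emph{Step IV: a place where the surface is flat.} Fix $\eta\in(0,1)$, and choose $L$ so that the right side of \eqref{eq.deep} is less than $\eta$ for $I=[2,5]$. By the weak type inequality for the maximal function, there are $x_k\in[3,4]$ such that, for all $t\le1$ and $T_t=\{|x-x_k|<t\}$,
\begin{equation}\label{eq.maximal}
\int_{T_t}\fe\le CEt,\qquad\int_{T_t\cap\{y>L\delta\}}\fe\le C\eta Et,\qquad\int_{T_t}\chi Y_x^2\le o(\delta)\,t.
\end{equation}
Here and below $C$ does not depend on $\eta$. Let $x_k\to x_*$ and $q_*=x_*^{N-1}$.

Magnify by $1/\delta$ around $(x_k,0)$. This gives natural windows, in which $w\to q_*(y-q_*^2)$. In them $v\to v_\infty$ locally uniformly, and $\chi\to\chi_\infty\in\{0,1\}$ in $L^1_{\loc}$ by Proposition \ref{prop.DY}(i). The limit $v_\infty$ is subharmonic, and harmonic where positive. It therefore satisfies \eqref{eq.mult} with $a=1$, and comparison with \eqref{eq.mult} for $v$ gives strong convergence in $W^{1,2}_{\loc}$. So $(v_\infty,\chi_\infty)$ satisfies \eqref{eq.stat} with $a=1$ and $\lambda=y$.

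By \eqref{eq.maximal} and $E\le C\delta$, we have $\partial_xv_\infty=0$ and
\[
\int_{\{|x|<1,\ y>0\}}\chi_\infty|\partial_yv_\infty-q_*|^2+|y-q_*^2|\,\bigl|\chi_\infty-\chi_{\{y>q_*^2\}}\bigr|<\infty.
\]
Hence $v_\infty=q_*(y-y_*)^+$, with $y_*>0$ by \eqref{eq.growth}. Stationarity shows that $\chi_\infty$ is a constant $c\in\{0,1\}$ in $\{0<y<y_*\}$, and that $q_*^2=(1-c)y_*$. So $c=0$ and $y_*=q_*^2$. By Proposition \ref{prop.reg}, back in the window at scale $r_k$,
\begin{equation}\label{eq.unif}
\nabla v\to q_*e_2\quad\text{uniformly in the fluid within distance $O(\delta)$ of }(x_k,0).
\end{equation}

\emph{Step V: the flux at that place.} Let $t=L\delta/\eta$. Let $\zeta_0\ge0$ be a bump with integral $1$, supported in $|x-x_k|<t$, with $\zeta_0+t|\zeta_0'|\le C/t$. Use \eqref{eq.horiz} with a function $\zeta$ that equals $\int_0^x\zeta_0$ for $x\le5$ and decreases to $0$ on $[5,6]$ in a fixed way. By \eqref{eq.maximal}, the error in \eqref{eq.master} is still $o(E)$, and $\sE$ has no atom at $x_*$. After division by $E$, the terms without the factor $\zeta_0$ tend to
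\[
\int_5^6\zeta'\sR\,dx+\int_{x_*}^6\zeta\,d\sR=-\sR(x_*).
\]
Using \eqref{eq.maximal} and $w_x=O(\delta+y)$ in the other terms, we find
\begin{equation}\label{eq.flux}
\frac1E\int\zeta_0\bigl(\chi(Y_y^2-Y_x^2)-\fp\bigr)=\sR(x_*)+O(\eta)+o(1).
\end{equation}

On the other hand, $\dv\tilde f_Z(\nabla Y,z)=0$ in the fluid. Let $\varphi=\zeta_0(x)\vartheta(y)$, where $\vartheta$ decreases linearly from $1$ at $L\delta$ to $0$ at $2L\delta$. Multiply the equation by $(v-s)^+\varphi Y_y$, integrate by parts, and let $s\downarrow0$:
\[
\int\chi\bigl(\tilde f\,\partial_y(v\varphi)+v\varphi\,\tilde f_y-Y_y\,\tilde f_Z\cdot\nabla(v\varphi)\bigr)=0.
\]
On $\supp\varphi$ we have $v\le CL\delta$. So by \eqref{eq.maximal} the terms containing $v\nabla\varphi$ are $O(\eta E)$. By \eqref{eq.unif} and \eqref{eq.small}, the others equal $q_*\int\chi\varphi(Y_x^2-Y_y^2)+o(E)$. Removing $\vartheta$ costs another $O(\eta E)$. Since $\fp\ge0$, \eqref{eq.flux} now gives $\sR(x_*)\le C\eta$. For small $\eta$ this contradicts \eqref{eq.Rpos}.
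\end{proof}

\begin{theorem}\label{thm.surface}
Near $0$ we have $\cC\cap\{u>0\}=\cC\cap\{y>\gamma(x)\}$, where $\gamma$ is $C^1$, $\gamma(x)/U(x)^2\to1$ and $\gamma'(x)\to0$ as $x\to0^+$.
\end{theorem}

\begin{proof}
Consider the natural windows $((r,0),U(r)^2,U(r))$. By Proposition \ref{prop.energy}, the wave energy in them is $O(\delta^{1/2})$. Hence $\chi\to\chi_{\{y>1\}}$ in $L^1_{\loc}$ and $v\to(y-1)^+$ in $W^{1,2}_{\loc}$. Proposition \ref{prop.reg} gives the assertion in the region $y<LU(x)^2$, for every fixed $L$ and small $x$.

It remains to exclude zeros $(r_k,y_k)\to0$ in $\cC$ with $y_k/U(r_k)^2\to\infty$. By Lemma \ref{lem.zero} we would have $y_k/r_k\to0$. The windows $((r_k,y_k),y_k/2,U(r_k))$ are deep. In them $v\to y+2$ in $W^{1,2}(B_1)$, by Proposition \ref{prop.energy} and Lemma \ref{lem.est}(i). Lemma \ref{lem.zero} then gives $v(0)>0$, a contradiction.
\end{proof}

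\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Proposition \ref{prop.growth} gives \eqref{eq.growth}, so Proposition \ref{prop.DY}(iii) applies at every point of $S$. Translate the point to $0$.

In the first alternative, apply Proposition \ref{prop.reg} to the windows $(0,r,\sqrt r)$. In each annulus $r/2<|z|<2r$, the free boundary consists of two $C^1$ arcs with the fluid between them. Their slopes tend to $\pm1/\sqrt3$ as $r\to0$. So $0$ is a Stokes corner.

In the second alternative, Theorem \ref{thm.surface} and its mirror image describe the fluid near $\Pi$. Theorem \ref{thm.nodal} describes it near the nodal rays. Lemma \ref{lem.zero} gives $u>0$ in the remaining directions. Since $U(x)^2=x^{2N-2+o(1)}$, the origin is a flat point of order $N$.

In both cases $\gamma(x)>0$ for small $x\ne0$, so $0$ is isolated in $S$. As $S$ is closed in $\Omega$, it is locally finite.
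\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
At a flat point, $\Gamma_1$ is a part of the free boundary that has positive length and has fluid on both sides. A weak solution has no such arc. The result follows from Theorem \ref{thm.B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
The coefficient $a$ is now analytic. Let $\mathbf n$ be the unit normal of the curve $y=x^{2N-2}$ that points to larger $y$. The Cauchy--Kovalevskaya theorem gives an analytic solution $w$ of the interior equation near $0$ with
\[
w=0,\qquad\partial_{\mathbf n}w=x^{N-1}\qquad\text{on }y=x^{2N-2}.
\]
Then $|\nabla w|^2=y$ on the curve. Since $\nabla w(0)=0$, the lowest homogeneous part of $w$ is harmonic. The Cauchy data identify it as $\operatorname{Im}z^N/N$. In a small disc put
\[
u=|w|\,\chi_{\{y>x^{2N-2}\}}.
\]
Conditions (i) and (ii) of Definition \ref{def.sol} are clear. Since $f$ is even in $P$ and $\{w=0\}$ is a null set, the integrand in \eqref{eq.stat} equals a.e.\ that of $w$ on $\{y>x^{2N-2}\}$. Integration by parts leaves only the integral of $\pm(\lambda-\Lambda(|\nabla w|^2,y))\,\xi\cdot\mathbf n$ over the curve, and this vanishes. So $u$ is a subsonic variational solution. Its leading term and Theorem \ref{thm.B} show that $0$ is a flat point of order $N$.
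\end{proof}

\appendix

\section{Proof of Lemma \ref{lem.cancel}}\label{app.A}

We use the kernel from \cite[Appendix B]{DY}. Subtracting the solution in $H^1_0(B_1)$ of $\Delta R=\dv F$, we may assume $F=0$. By mollification we may also assume that $Y$ is smooth in $B_{7/8}$. Then $\mu(B_{3/4})\le C\|\nabla Y\|_1$, and in $B_{3/4}$
\[
\partial Y=H+\frac1{4\pi}\int_{B_{3/4}}\frac{d\mu(\zeta)}{z-\zeta},
\]
where $H$ is holomorphic and $|H|\le C\|\nabla Y\|_1$ in $B_{1/2}$. The terms of $\int\varphi(\partial Y)^2$ that contain $H$ satisfy the required bound. The remaining term is a multiple of the integral against $\mu\otimes\mu$ of
\[
\int\frac{\varphi(z)\,dz}{(z-\zeta)(z-\zeta')}=\frac{T(\zeta)-T(\zeta')}{\zeta-\zeta'},\qquad T(\zeta)=\int\frac{\varphi(z)\,dz}{z-\zeta},
\]
where $dz$ is area measure. This kernel is bounded by $C\|\varphi\|_{C^2}$.\qed

\section{Proof of Lemma \ref{lem.back}}\label{app.B}

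\emph{Step I: solvability.} Let $V$ be $A$ or $U^3$. Its index of regular variation is less than $3N$. By \cite[Theorem 1.8.2]{BGT} we may replace $V$ by an equivalent smoothly varying function. Near $0$, the barrier
\[
B=V(|z|)\cos(4N\arg z-\tfrac12)
\]
is comparable to $V(|z|)$ in $\cC$ and satisfies $\Delta B\le-B/|z|^2$.

Measure functions by their $C^{2,\alpha}$ norms in the windows at all small scales, that is, with weight $A$. By the barrier and Schauder estimates, the Dirichlet problem for $\Delta$ in $\cC\cap B_{2r_0}$ is solvable in this norm, with bounds on $B_{3r_0/2}$ independent of $r_0$. The interior equation is
\[
\Delta w=-\frac{2a_t}a\,D^2w[\nabla w,\nabla w]-\frac{a_y}a\,w_y.
\]
On bounded sets of $w$, its right side is $O(r_0)$ in the corresponding weighted $C^\alpha$ norm. Cut off the right side and the boundary data between $|z|=r_0$ and $|z|=3r_0/2$. For small $r_0$, Schauder's fixed point theorem in the $C^2_{\loc}$ topology gives a solution near $0$, for any boundary data of finite norm. By Lemma \ref{lem.zero}, the trace of $u$ on the slanted side has finite norm.

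\emph{Step II: two solutions.} Let $w_0$ have data $u$ on the slanted side and $0$ on $\Pi$. Its blow-up limits are harmonic, are $O(|z|^N)$, and have the boundary values of $W$. By the Phragm\'en--Lindel\"of principle they equal $W$. Put $q(x)=\partial_yw_0(x,0)$. In windows, $q$ is bounded in $C^{1,\alpha}$ and tends to $x^{N-1}$ in $C^1$.

Mollify $q^3$ near each $x$ at the scale $x\delta(x)$, using a dyadic partition of unity, and call the result $\mathsf d$. Rescaled like $u$, it satisfies
\[
\|\mathsf d-\delta q^3\|_{C^1}\le C\delta^{1+\alpha},\qquad\|\mathsf d\|_{C^{1,\alpha}}\le C\delta,\qquad\|\mathsf d\|_{C^{2,\alpha}}\le C.
\]
Let $w$ have data $u$ on the slanted side and $-\mathsf d$ on $\Pi$. In the original variables $w-w_0$ solves $\dv(\mathbf A\nabla(w-w_0))=0$, with $|\mathbf A-2I|+|z||\nabla\mathbf A|=O(|z|)$. The barrier with $V=U^3$ gives $|w-w_0|\le CU(|z|)^3$, which is $O(\delta)$ in windows. The boundary $C^{1,\alpha}$ estimate \cite[Corollary 8.36]{GT} gives $\|w-w_0\|_{C^{1,\alpha}}\le C\delta$. Interpolating with the $C^{2,\alpha}$ bound, we get
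\[
\|w-w_0\|_{C^2}\le C\delta^\alpha.
\]
This proves all assertions except the one about $G$.

\emph{Step III: the Bernoulli defect.} In the original variables $G=\Lambda(y,y)-\Lambda(|\nabla w|^2,y)$. The function $\Lambda_t=a+2ta_t$ is $C^1$ and equals $1$ at $(0,0)$. So in windows $\delta G=\varkappa\,(y-\delta|\nabla w|^2)$, with $\|\varkappa-1\|_{C^1}=O(r)$. Write $w=-\mathsf d+yw_y(x,0)+R$, where $|R|+|R_x|+y|R_y|\le Cy^{1+\alpha}$. Then
\[
\varrho=y-\delta|\nabla w|^2-\frac wq=y\Bigl(1-\frac{w_y(x,0)}q\Bigr)+\frac{\mathsf d-\delta q^3}q+\delta\bigl(q^2-|\nabla w|^2\bigr)-\frac Rq.
\]
The first bracket is $O(\delta^\alpha)$ in $C^1$. The function $q^2-|\nabla w|^2$ and its $x$-derivative are $O(\delta^\alpha+y^\alpha)$, and its $y$-derivative is bounded. Each of the four terms therefore satisfies \eqref{eq.rho}.\qed

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} (2) \textbf{95} (1972), 417--491.

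\bibitem{AC} H.~W. Alt and L.~A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} \textbf{325} (1981), 105--144.

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli and A. Friedman, A free boundary problem for quasilinear elliptic equations, \emph{Ann. Scuola Norm. Sup. Pisa} (4) \textbf{11} (1984), 1--44.

\bibitem{AFT} C.~J. Amick, L.~E. Fraenkel and J.~F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} \textbf{148} (1982), 193--214.

\bibitem{BSS} G.~R. Baker, P.~G. Saffman and J.~S. Sheffield, Structure of a linear array of hollow vortices of finite cross-section, \emph{J. Fluid Mech.} \textbf{74} (1976), 469--476.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie and J.~L. Teugels, \emph{Regular variation}, Cambridge Univ. Press, 1987.

\bibitem{BG} F.~P. Bretherton and C.~J.~R. Garrett, Wavetrains in inhomogeneous moving media, \emph{Proc. Roy. Soc. London Ser. A} \textbf{302} (1968), 529--554.

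\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, \emph{J. Amer. Math. Soc.} \textbf{4} (1991), 553--586.

\bibitem{DHN} G. De Philippis, J. Hirsch and M. Nahon, Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems, arXiv:2609.12180.

\bibitem{DPY} L. Du, Y. Pu and C. Yang, Nonexistence of cusp singularities for gravity waves of extreme form, arXiv:2611.11776.

\bibitem{DY} L. Du and C. Yang, On the Stokes conjecture for compressible gravity waves of extreme form, arXiv:2410.04178.

\bibitem{DY2} L. Du and C. Yang, Full-density degenerate stagnation points for water waves with general vorticity, arXiv:2608.04280.

\bibitem{DYZ} L. Du, C. Yang and F. Zhang, Optimal local gradient estimate for gravity water waves and its application to the Stokes conjecture, arXiv:2611.24046.

\bibitem{EM} L.~C. Evans and S. M\"uller, Hardy spaces and the two-dimensional Euler equations with nonnegative vorticity, \emph{J. Amer. Math. Soc.} \textbf{7} (1994), 199--219.

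\bibitem{Ga} G.~P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.

\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{KW} D. Kriventsov and G.~S. Weiss, Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries, arXiv:2306.10131.

\bibitem{Li} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} (2) \textbf{149} (1999), 785--829.

\bibitem{LSW} W. Littman, G. Stampacchia and H.~F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} (3) \textbf{17} (1963), 43--77.

\bibitem{LH} M.~S. Longuet-Higgins, Integral properties of periodic gravity waves of finite amplitude, \emph{Proc. Roy. Soc. London Ser. A} \textbf{342} (1975), 157--174.

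\bibitem{Mc} S. McCurdy, Non-existence of cusps for a free-boundary problem for water waves, \emph{Interfaces Free Bound.} \textbf{27} (2025), 1--11.

\bibitem{Pl} P.~I. Plotnikov, Proof of the Stokes conjecture in the theory of surface waves, \emph{Stud. Appl. Math.} \textbf{108} (2002), 217--244.

\bibitem{RW} A. Ramadan and S. Walsh, Compressible steady water waves, arXiv:2610.01883.

\bibitem{ST} E. Shargorodsky and J.~F. Toland, Bernoulli free-boundary problems, \emph{Mem. Amer. Math. Soc.} \textbf{196} (2008), no.~914.

\bibitem{Sr} V.~P. Starr, Momentum and energy integrals for gravity waves of finite height, \emph{J. Marine Res.} \textbf{6} (1947), 175--193.

\bibitem{St} G.~G. Stokes, \emph{Mathematical and physical papers}, Vol.~I, Cambridge Univ. Press, 1880, 225--228.

\bibitem{VW} E. V\u arv\u aruc\u a and G.~S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} \textbf{206} (2011), 363--403.

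\bibitem{VW2} E. V\u arv\u aruc\u a and G.~S. Weiss, The Stokes conjecture for waves with vorticity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{29} (2012), 861--885.

\end{thebibliography}
\end{document}
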